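\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\R{\mathbb{R}}
\def\M{\mathbf{M}}
\def\g{\mathbf{g}}
\def\Rm{\mathbf{R}}
\def\U{\mathcal{U}}
\def\cW{\mathcal{W}}
\def\cD{\mathcal{D}}
\def\cP{\mathcal{P}}
\def\cF{\mathcal{F}}
\def\cS{\mathcal{S}}
\def\Lb{\underline{L}}

\title[Positive mass under the null energy condition]{The positive mass theorem and its case of equality under the null energy condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The spacetime positive mass theorem is usually proved under the dominant energy condition.
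We show that the null energy condition suffices, both for the inequality and for its case of equality, when the spacetime is globally hyperbolic and has a complete null infinity.
Such a spacetime satisfies $E\ge|P|$, and $E=|P|$ holds only for Minkowski space.
The result is valid in all dimensions, allows for black holes and radiation, and uses the standard decay rate $\tau>\frac{n-2}2$.
No spin structure and no generic condition is assumed.
The proof is based on null Busemann functions and a Liouville-type argument for the time delay of light.
We also treat an averaged energy condition.
\end{abstract}

\maketitle

\section{Introduction}

An isolated system in general relativity has a total energy $E$ and a total linear momentum $P$.
Both can be read off from an initial data set $(M^n,g,k)$, $n\ge3$, with an end on which $g-\delta=O_2(r^{-\tau})$ and $k=O_1(r^{-\tau-1})$ for some $\tau>\frac{n-2}2$:
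\begin{equation}\label{EP}
\begin{split}
E&=\frac1{2(n-1)\omega_{n-1}}\lim_{r\to\infty}\int_{S_r}(g_{ij,i}-g_{ii,j})\nu^j\,dA,\\
P_i&=\frac1{(n-1)\omega_{n-1}}\lim_{r\to\infty}\int_{S_r}(k_{ij}-(\tr_gk)g_{ij})\nu^j\,dA.
\end{split}
\end{equation}
Here $\omega_{n-1}=|S^{n-1}|$, and the limits exist when the energy and momentum densities $\mu$ and $J$ are integrable.
The basic fact about these quantities is the positive mass theorem.

\begin{theorem}\label{T:PMT}
A complete asymptotically flat initial data set which obeys the dominant energy condition $\mu\ge|J|$ has $E\ge|P|$.
\end{theorem}

This goes back to Schoen--Yau \cite{SY} and Witten \cite{Witten}; see \cite{EHLS,HKK} for other proofs, and \cite{HKLZ} for arbitrary dimensions, the precise decay hypotheses and further references.
The case $E=|P|$ was studied by Beig--Chru\'sciel \cite{BC} and Huang--Lee \cite{HL}.
Hirsch--Zhang \cite{HZ} settled it for $n=3$ under optimal decay: the data come from Minkowski space.
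In higher dimensions pp-waves can occur as well \cite{HL2,HZ2,HH}.

\medskip

The dominant energy condition is a strong restriction on the matter.
A scalar field violates it as soon as the potential becomes negative.
In contrast, Penrose's singularity theorem and Hawking's area theorem need only the \emph{null energy condition} (NEC)
\[
\Ric_\g(X,X)\ge0\qquad\text{for all null vectors }X,
\]
which holds for every potential and gives no sign to $\mu$.
It is natural to ask whether the positivity of mass, and the characterization of Minkowski space as the only massless state, also belong to this more general level.

\medskip

Penrose--Sorkin--Woolgar \cite{PSW} discovered that negative mass produces a null line, that is, an inextendible achronal null geodesic.
They deduced a positivity theorem for $n=3$ by assuming that complete null geodesics focus, which follows from an averaged energy condition together with a generic condition.
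This assumption fails in Minkowski space, so the method does not see the case of equality.
Cameron \cite{Cameron} extended it to higher dimensions, again without rigidity.
Chru\'sciel--Galloway \cite{CG} and Chru\'sciel \cite{Chrusciel} replaced the generic condition by splitting theorems, for metrics which are uniformly Schwarzschildian.
As is pointed out in \cite{Chrusciel}, for zero mass these asymptotics are too restrictive to give a useful rigidity statement.
Galloway \cite{Galloway} proved that an asymptotically simple \emph{vacuum} spacetime with a null line is Minkowski space.
We also mention the time delay theorems of \cite{GW}, and the recent paper \cite{HKP} on weakened energy conditions for initial data.

\medskip

In this paper we prove the full statement, including rigidity, under the NEC.
We first describe the asymptotics.
Let $\eta$ be the Minkowski metric in coordinates $(t,x)\in\R\times\R^n$, let $D$ be its connection, and put
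\[
r=|x|,\qquad u=t-r,\qquad v=t+r,\qquad\langle u\rangle=\sqrt{1+u^2},\qquad\sigma=\sqrt{\langle u\rangle\langle v\rangle}.
\]
We measure vectors, and hence tensors, with the norm
\[
\|X\|^2=\frac{\langle v\rangle}{\langle u\rangle}du(X)^2+\frac{\langle u\rangle}{\langle v\rangle}dv(X)^2+|X^\perp|^2,
\]
where $X^\perp$ is the part of $X$ tangent to the coordinate spheres.
These are the weights of the edge-b geometry of Hintz--Vasy \cite{HV}.
Spacetimes are smooth, connected and time-oriented.

\begin{definition}\label{D:AF}
A spacetime $(\M^{n+1},\g)$ is \emph{asymptotically flat} if there are an open set $\U\subset\M$ with coordinates $(t,x)$ and constants $\tau>\frac{n-2}2$, $\epsilon>0$ with the following property.
For every $\Lambda>0$ there are $R$ and $C$ such that
\[
\U_{\Lambda,R}=\{|t|\le r+\Lambda,\ r\ge R\}
\]
lies in the range of the chart and is closed in $\M$, and on this set $h=\g-\eta$ satisfies
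\begin{equation}\label{decay}
\|D^lh\|\le C\sigma^{-\tau-l},\quad l=0,1,2,\qquad\qquad\|\Ric_\g\|\le C\sigma^{-n-\epsilon}.
\end{equation}
\end{definition}

On $\{|t|\le r/2\}$ we have $\sigma\approx r$ and $\|\cdot\|$ is comparable to the Euclidean norm, so \eqref{decay} is the usual falloff at spatial infinity.
We take $\partial_t$ to be future directed there, and let $(E,P)$ be the energy-momentum \eqref{EP} of the end $\{t=0\}$.
Near null infinity \eqref{decay} is weaker than what radiation produces: for $n=3$ and bounded $u$, a metric in Bondi--Sachs form has $\|h\|=O(r^{-1})=O(\sigma^{-2})$.
The Schwarzschild and Kerr metrics satisfy \eqref{decay} when $r$ is a tortoise coordinate.
That $\Lambda$ is arbitrary expresses the completeness of null infinity.
Since $R$ and $C$ depend on $\Lambda$, nothing is assumed about timelike infinity.

Let $\xi\in S^{n-1}$ and $c\in\R$.
A causal curve \emph{arrives at} $(c,\xi)$ if towards the future it ends up in $\U$ with $r\to\infty$, $u\to c$ and $t-\xi\cdot x\to c$.
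It \emph{departs from} $(c,\xi)$ if towards the past it ends up in $\U$ with $r\to\infty$, $v\to c$ and $t-\xi\cdot x\to c$.
These pairs are the points of future and past null infinity.

\begin{theorem}\label{T:main}
Let $(\M^{n+1},\g)$, $n\ge3$, be a globally hyperbolic, asymptotically flat spacetime satisfying the null energy condition.
Then $E\ge|P|$.
Moreover, the following are equivalent:
\begin{enumerate}
\item[(a)] $E=|P|$;
\item[(b)] a null line runs from a point of past null infinity to a point of future null infinity;
\item[(c)] $(\M,\g)$ is isometric to Minkowski space $\R^{n,1}$.
\end{enumerate}
\end{theorem}

The spacetime may have any topology, and it may contain black holes, white holes and other ends.
It is enough that the domain of outer communications be globally hyperbolic, since the theorem can be applied to that domain.
The implication (b)$\Rightarrow$(c) extends Galloway's rigidity theorem from vacuum to arbitrary matter obeying the NEC.
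Away from infinity, the pointwise energy condition can be dropped altogether.

\begin{theorem}\label{T:averaged}
Let $(\M^{n+1},\g)$, $n\ge3$, be globally hyperbolic and asymptotically flat.
Suppose that
\begin{equation}\label{A}
\int_\gamma\Ric_\g(\dot\gamma,\dot\gamma)\,d\lambda\ge0
\end{equation}
for every affinely parametrized null geodesic segment $\gamma$ with both endpoints in $\U$.
Then $E\ge|P|$.
If $E=0$, or if $E=|P|$ and the scalar curvature of $\g$ vanishes on $\U$, then $(\M,\g)$ is Minkowski space.
\end{theorem}

Unlike Theorem \ref{T:PMT}, these results concern the whole spacetime, and this is unavoidable.
The Schwarzschild metric with negative mass shows that global hyperbolicity is needed.
For the completeness of null infinity, consider
\[
\g=\bigl(1+F(t^2-r^2)\bigr)^{-2}\eta\qquad\text{on }\R^{n+1},
\]
where $F$ is smooth, convex, and vanishes exactly on $(-\infty,-1]$.
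This is a vacuum bubble of the kind studied in \cite{CDL}.
Since $t^2-r^2$ is affine along null straight lines, $1+F$ is convex along them, which is the NEC for $\g$.
The metric is globally hyperbolic and not flat.
It equals $\eta$ for $r^2\ge t^2+1$, so $E=|P|=0$, but its future null infinity stops at $u=0$.

\medskip

Our starting point is the argument of \cite{HZ}, in which $E=|P|$ yields a foliation by flat planes and Liouville's theorem removes the remaining curvature.
The spacetime harmonic functions used there require the dominant energy condition.
We replace them with two null Busemann functions $B^\pm$, the earliest arrival time and the latest departure time in a direction $\xi$.
The gap between a level set of $B^+$ and a level set of $B^-$ behaves like a superharmonic function on $\R^{n-1}$, and its flux at infinity is a multiple of $E+P\cdot\xi$.
As in \cite{PSW,Chrusciel}, we look for a fastest signal and apply the maximum principle of \cite{Galloway} to it.
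The main new step is a Liouville argument at infinity which covers the borderline case of zero flux.
In that case all level sets turn out to be totally geodesic, and the Bianchi identities then force the metric to be flat.

\section{Preliminaries}\label{S:prelim}

From now on $(\M,\g)$ is globally hyperbolic and asymptotically flat, and satisfies \eqref{A}.
Note that \eqref{A} follows from the NEC, and that it implies the NEC on $\U$.
We use standard causality theory freely \cite{ONeill}.
Every statement has a time-reversed version, obtained from $(t,x)\mapsto(-t,-x)$.
We may assume that
\[
\epsilon\le\min\{\tfrac14,\ 2\tau+2-n\},
\]
and we note that $\tau/2>1/4$.
Our curvature convention is $\Rm(X,Y,Z,W)=\g(\Rm(X,Y)Z,W)$ with $\Rm(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, and $k$ is the covariant derivative of the future unit normal.

\medskip

Put $\bar u=\operatorname{arsinh}u$, $\bar v=\operatorname{arsinh}v$ and $\zeta=\bar u+\bar v$.
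The function $\zeta$ has the sign of $t$.

\begin{lemma}\label{L:causal}
Let $\Lambda\ge2$, let $R$ be sufficiently large, and write $\cW=\U_{\Lambda,R}$.
There is a compact set $K\subset\M$ such that the following hold.
\begin{enumerate}
\item The field $Z=\partial_{\bar u}+\partial_{\bar v}$ is future timelike on $\cW$.
Along a future causal curve in $\cW$, $\zeta$ is strictly increasing, and $\bar u,\bar v$ decrease by at most $CR^{-\tau/4}$.
If the curve is future inextendible, then $u$ is bounded and $v\to\infty$.
\item A future causal curve which starts outside $J^-(K)$ and ends in $\cW\cap\{u\le\Lambda-1\}$ is contained in $\cW$.
\item The set $J^-(K)\cap\cW\cap\{t\ge0\}$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sigma^{-2}\eta=-d\bar u\,d\bar v+\sigma^{-2}r^2g_{S^{n-1}}$ and $\sigma^{-2}\|\cdot\|^2=d\bar u^2+d\bar v^2+\sigma^{-2}r^2g_{S^{n-1}}$.
By \eqref{decay}, $Z$ is timelike, and every future causal vector $X$ satisfies
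\[
d\zeta(X)>0,\qquad d\bar u(X),\ d\bar v(X)\ge-C\sigma^{-\tau}d\zeta(X).
\]
Since $\sigma^2\ge r$ and $\sigma^2\ge e^{|\zeta|}/4$, we have $\int\sigma^{-\tau}d\zeta\le CR^{-\tau/4}$.
As inextendible causal curves leave every compact set, (1) follows.

The boundary of $\cW$ consists of the compact face $r=R$ and the faces $u=\Lambda$ and $v=-\Lambda$.
For $|u|\le\Lambda$ and large $v$ we have $\sigma^{-\tau}\approx e^{-\tau\bar v/2}$, so the radial curves $\bar u=\mathrm{const}-e^{-\tau\bar v/4}$ are timelike there.
Hence, if $K=\cW\cap\{r\le R'\}$ with $R'$ large, the face $u=\Lambda$ lies in $J^+(K)$.
Likewise the face $v=-\Lambda$ lies in $J^-(K)$.

Follow a curve as in (2) backwards from its endpoint.
By (1) it cannot reach the face $u=\Lambda$, and the other two faces lie in $J^-(K)$.
So it never leaves $\cW$.
For (3), let a future causal curve run from $z\in\cW\cap\{t\ge0\}$ to $K$, with $r(z)$ large.
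As long as it stays in $\cW$, the function $v$ remains large.
Thus it meets the face $u=\Lambda$ at a point with large $v$.
This point lies in the compact set $J^+(K)\cap J^-(K)\cap\cW$, which bounds $r(z)$.
\end{proof}

Fix $\xi\in S^{n-1}$ and rotate so that $\xi\cdot x=x_n$.
We use the coordinates
\[
p=t-x_n,\qquad s=\tfrac12(t+x_n),\qquad y=(x_1,\dots,x_{n-1}),
\]
in which $\eta=-2\,dp\,ds+|dy|^2$ and $\partial_s=\partial_t+\partial_{x_n}$, and the weights
\[
\varrho=(s^2+|y|^2)^{1/2},\qquad w=(s^2+|y|^4)^{1/4},\qquad a=w/\varrho,\qquad q=w^2/\varrho.
\]
For large $\varrho$ we have $\varrho^{1/2}\lesssim w\lesssim\varrho$ and $q\approx1+|y|^2/\varrho$.
If $s'\ge s\ge-|y|$, the weights at $(s',y)$ satisfy $\varrho'\approx\varrho+s'-s$ and $w\lesssim w'\lesssim w(\varrho'/\varrho)^{1/2}$.
Therefore
\begin{equation}\label{integral}
\int_s^\infty(a^2w^{-\beta})(s',y)\,ds'\lesssim qw^{-\beta}\qquad\text{for }\beta>0,\ s\ge-|y|.
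\end{equation}
Below, $c$ ranges over a bounded open interval $I$.
Constants may depend on $I$, but not on $c$ or $\xi$.

\begin{lemma}\label{L:frame}
For large $\varrho_0$, the region $\cS_c=\{|p-c|\le q/10,\ \varrho\ge\varrho_0\}$ lies in some $\U_{\Lambda,R}$.
On it $r\approx\varrho$, $\sigma\approx w$, and the \emph{boosted frame}
\[
a\,\partial_p,\qquad a^{-1}\partial_s,\qquad\partial_{y_1},\dots,\partial_{y_{n-1}}
\]
has bounded norm.
In this frame $\eta$ has constant components, $D^lh=O(w^{-\tau-l})$ for $l\le2$, and $\Rm=O(w^{-2-\tau})$.
\end{lemma}

\begin{proof}
On $\cS_c$ we have $t^2+r^2\approx\varrho^2$, and $r^2-t^2=|y|^2-2ps$ differs from $|y|^2$ by at most $\frac15|y|^2+C|s|$.
So $|t|\le r+C$, $r\approx\varrho$, and $\sigma^4=1+2(t^2+r^2)+(r^2-t^2)^2\approx w^4$.
Let $t\ge0$; the other case is symmetric.
Then $\langle v\rangle\approx\varrho$ and $\langle u\rangle\approx q$, so $\langle u\rangle/\langle v\rangle\approx a^2$.
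We have $du(\partial_s)=(r-x_n)/r$, $|\partial_s^\perp|=|y|/r$ and $|du(\partial_{y_i})|\le|y|/r$.
Together with
\begin{equation}\label{angle}
\frac{|y|^2}{2r}\le r-x_n=p-u
\end{equation}
and $p\lesssim\langle u\rangle$, this gives $\|\partial_s\|\lesssim a$ and $\|\partial_{y_i}\|\lesssim1$.
The bound $\|\partial_p\|\lesssim a^{-1}$ is immediate, and the rest follows from \eqref{decay}.
\end{proof}

The energy-momentum enters through the following general form of the Shapiro time delay, which we prove in Appendix \ref{A:delay}.
Put
\[
m_\xi=E+P\cdot\xi,\qquad
\Gamma(y)=\begin{cases}-4\log|y|,&n=3,\\[2pt]\frac{(n-1)\omega_{n-1}}{(n-3)\omega_{n-2}}|y|^{3-n},&n\ge4.\end{cases}
\]

\begin{proposition}\label{P:delay}
For every $b\in\R$ there is a constant $\ell_b$, equal to zero if $n\ge4$, such that
\[
\frac12\int_{-\infty}^\infty h_{ss}(b,s,y)\,ds=\ell_b+m_\xi\Gamma(y)+O(|y|^{3-n-\epsilon})\qquad\text{as }|y|\to\infty.
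\]
\end{proposition}

Finally, we recall the maximum principle of \cite[Section III]{Galloway}.
We write $\chi$ for the null second fundamental form with respect to a future null normal, and $\theta=\tr\chi$.

\begin{theorem}[Galloway]\label{T:Galloway}
Let $S_1,S_2$ be achronal topological hypersurfaces, ruled by future and by past directed null geodesics respectively.
Suppose that they meet at $z$, and that near $z$:
\begin{enumerate}
\item $S_2$ lies on the future side of $S_1$;
\item for every $\delta>0$, $S_1$ is touched at each point from the past by a smooth null hypersurface with $\theta\ge-\delta$, and the forms $\chi$ of these hypersurfaces are locally uniformly bounded below;
\item for every $\delta>0$, $S_2$ is touched at each point from the future by a smooth null hypersurface with $\theta\le\delta$.
\end{enumerate}
Then $S_1$ and $S_2$ coincide near $z$ and form a smooth null hypersurface with $\theta=0$.
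\end{theorem}

\section{Null Busemann functions}\label{S:Busemann}

For $z\in\M$ we define
\begin{align*}
B^+(z)&=\inf\{c:\text{ a causal curve from $z$ arrives at }(c,\xi)\},\\
B^-(z)&=\sup\{b:\text{ a causal curve to $z$ departs from }(b,\xi)\},
\end{align*}
with $\inf\varnothing=\infty$ and $\sup\varnothing=-\infty$.
Both functions are nondecreasing along future causal curves.
We set
\[
\cP_c=\{B^+\le c\},\qquad\cF_b=\{B^-\ge b\}.
\]
In Minkowski space $B^\pm=p$, and these sets are half-spaces.
In general we locate $\partial\cP_c$ with the barriers
\[
\phi_c^\pm(s,y)=c-\frac12\int_s^\infty h_{ss}(c,s',y)\,ds'\pm A\int_s^\infty a^2w^{-2\tau}\,ds',
\]
defined for $s\ge-|y|$ and $\varrho\ge2\varrho_0$.
They depend continuously on $c$ and $\xi$.
The constant $A$ is chosen below, and $\varrho_0$ is then taken so large that $w^\tau\ge A$.
By \eqref{integral} and Lemma \ref{L:frame}, $\phi=\phi_c^\pm$ satisfies
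\begin{equation}\label{phi}
|\phi-c|\lesssim qw^{-\tau},\qquad|\partial_s\phi|\lesssim a^2w^{-\tau},\qquad|\partial_y\phi|\lesssim aw^{-\tau},
\end{equation}
with constants independent of $A$.
Since $\partial_ph_{ss}=O(aw^{-1-\tau})$, the values of $h_{ss}$ at $p=\phi$ and at $p=c$ differ by $O(a^2w^{-2\tau})$.
Let $X=\partial_s+(\partial_s\phi_c^-)\partial_p$ and $\nu=dp-d\phi_c^+$.
On the graphs $p=\phi_c^-$ and $p=\phi_c^+$ respectively, we obtain
\begin{align*}
\g(X,X)&=-2\partial_s\phi_c^-+h_{ss}+O(a^2w^{-2\tau})=(-2A+O(1))\,a^2w^{-2\tau},\\
\g^{-1}(\nu,\nu)&=2\partial_s\phi_c^+-h_{ss}+O(a^2w^{-2\tau})=(-2A+O(1))\,a^2w^{-2\tau}.
\end{align*}
Fix $A$ so that both are negative.
Then the curves $y=\mathrm{const}$ in the lower graph are timelike and arrive at $(c,\xi)$.
The upper graph is spacelike, and future causal curves cross it only in the direction of increasing $p-\phi_c^+$.

Take $\Lambda>\sup I+2$ large, then $R$ large, and let $\cW,K$ be as in Lemma \ref{L:causal}.
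Put
\[
\cD=\cW\cap\{t\ge0\},\qquad\cD'=\cD\setminus J^-(K),
\]
so that $\cD'$ contains all points of $\cD$ with large $r$.
Let $\Omega_c^\pm$ be the set of points of $\cD$ at which $\phi_c^\pm$ is defined and $p\le\phi_c^\pm$.
There we have $-2s\le p\le c+Cqw^{-\tau}$, which gives $r\lesssim\varrho$ and $s\ge-\varrho/10$.
Hence $\Omega_c^\pm$ is closed, and its boundary in $\cD$ lies on the graph of $\phi_c^\pm$.
Moreover, \eqref{angle} and $q\approx1+|y|^2/\varrho$ yield
\begin{equation}\label{uq}
u+\frac{|y|^2}{C\varrho}\le c+1\qquad\text{on }\Omega_c^\pm.
\end{equation}
In particular, by Lemma \ref{L:causal}(1), $q$ is bounded along every future causal curve in $\Omega_c^+$.

\begin{lemma}\label{L:barrier}
We have $\Omega_c^-\subset\cP_c$, $\ \cP_c\setminus J^-(K)\subset\cW$, and $\cP_c\cap\cD'\subset\Omega_c^+$.
\end{lemma}

\begin{proof}
The flow of $Z$ does not decrease $r$ on $\cD$, so its orbits stay in $\cD$ until $u=\Lambda$.
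By \eqref{uq}, an orbit starting in $\Omega_c^-$ meets the lower graph, along which one arrives at $(c,\xi)$.
This proves the first inclusion.

Let $z\in\cP_c\setminus J^-(K)$, and let $c'\in I$ with $c'>c$.
Some causal curve from $z$ arrives at a time less than $c'$, and it lies in $\cW$ by Lemma \ref{L:causal}(2).
If $z\in\cD'$, the curve lies in $\cD$.
It ends up in $\Omega_{c'}^+$ and cannot enter this set from outside, so $z\in\Omega_{c'}^+$.
Now let $c'\to c$.
\end{proof}

A \emph{null frame} is a frame $L,\Lb,e_1,\dots,e_{n-1}$ in which $L,\Lb$ are future null, $\g(L,\Lb)=-1$, and the $e_i$ are orthonormal and orthogonal to $L$ and $\Lb$.

\begin{lemma}\label{L:ray}
Let $\gamma(\lambda)$, $\lambda\ge0$, be a future inextendible null geodesic in $\Omega_c^+$ with $p\ge\phi_c^-$.
Let $\varrho_1=\varrho(\gamma(0))$.
The affine parameter can be normalized by $\dot s(0)=1$, and the following hold.
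\begin{enumerate}
\item $\gamma$ is future complete and arrives at $(c,\xi)$.
Along it $\dot s\approx1$, $\varrho\approx\varrho_1+\lambda$, $|dy/ds|\lesssim aw^{-\tau/2}$ and $|dp/ds|\lesssim a^2w^{-\tau}$.
\item $B^+(\gamma(0)-\delta\partial_p)<c$ for small $\delta>0$.
\item The past light cone of $\gamma(\lambda)$ satisfies $|\chi|\le\lambda^{-1}+C\varrho_1^{-1-\tau/2}$ at $\gamma(0)$, in the operator norm.
\item In a parallel null frame with $L=\dot\gamma$, all components of $\Rm$ are $O(\lambda^{-\tau/2})$.
This is uniform when the initial point and the initial frame range over a compact set.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a point of $\gamma$ and mark values at this point with a star.
In the coordinates
\[
\hat p=(p-c)/q_*,\qquad\hat s=(s-s_*)/\varrho_*,\qquad\hat y=(y-y_*)/w_*,
\]
Lemma \ref{L:frame} shows that $w_*^{-2}\g$ differs from $-2\,d\hat p\,d\hat s+|d\hat y|^2$ by $O(w_*^{-\tau})$ in $C^2$, on a ball of fixed radius.
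Give $\gamma$ unit Euclidean speed at the starred point.
For a definite time its acceleration is $O(w_*^{-\tau})$, and so is $\hat p$ by \eqref{phi}.
Hence the $\hat p$-component of its velocity is $O(w_*^{-\tau})$.
Since $\gamma$ is future null, the $\hat y$-component is $O(w_*^{-\tau/2})$ and the $\hat s$-component is close to $1$.
This gives the bounds for $dy/ds$ and $dp/ds$, and also
\[
\Big|\frac d{ds}\log\dot s\Big|\lesssim w^{-\tau}\varrho^{-1}\lesssim\varrho^{-1-\tau/2}.
\]
As $dy/ds$ is small and $s(0)\ge-\varrho_1/10$, we have $\varrho\approx\varrho_1+s-s(0)$.
So $\dot s\approx1$ and $\gamma$ is complete.
Since $q$ is bounded along $\gamma$, we get $p\to c$ and $|dy/ds|=O(s^{-1/2-\tau/4})$.
Thus $|y|^2/s\to0$, which means $p-u\to0$.

(2) Keep the function $y(s)$ and ask that $(\tilde p(s),s,y(s))$ be null.
In the boosted frame this is a quadratic equation for $a^{-2}\tilde p'$ with a small simple root.
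It therefore takes the form $\tilde p'=\Psi(\tilde p,s)$, and Lemma \ref{L:frame} gives $|\partial_p\Psi|\lesssim aw^{-1-\tau}\lesssim\varrho^{-1-\tau/2}$.
This is integrable in $s$.
So if $p-\tilde p=\delta$ initially, then $p-\tilde p$ stays comparable to $\delta$ and has a positive limit.

(3) The operator $\mathcal R=\Rm(\cdot,\dot\gamma)\dot\gamma$ on $\dot\gamma^\perp/\dot\gamma$ satisfies $|\mathcal R|\lesssim a^2w^{-2-\tau}\lesssim\varrho^{-2-\tau/2}$.
Let $Y''=-\mathcal RY$ with $Y(0)=\mathrm{Id}$ and $Y(\lambda)=0$, so that $\chi=Y'(0)$.
The Green's function of $-d^2/d\lambda_1^2$ on $[0,\lambda]$ satisfies $0\le G(\lambda_1,\lambda_2)\le\lambda_2$ and $|\partial_{\lambda_1}G|\le1$.
Since $\int\lambda_2|\mathcal R|\,d\lambda_2\le\frac12$ for large $R$, we get $|Y|\le2$ and $|Y'(0)|\le\lambda^{-1}+2\int|\mathcal R|$.

(4) Here constants may depend on the compact set.
Put $\lambda_+=1+\lambda$.
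Then $q\approx1$ and $w\approx a^{-1}\approx\lambda_+^{1/2}$, so we may replace $a$ by $\lambda_+^{-1/2}$ in the boosted frame.
The components $(X^p,X^s,X^y)$ of a parallel field in this frame satisfy
\[
\dot X=\frac1{2\lambda_+}(X^p,-X^s,0)+O(\lambda_+^{-1-\tau/2})|X|.
\]
Hence $|\Lb|\lesssim\lambda_+^{1/2}$.
If $X\perp\dot\gamma$, then $X^p=O(\lambda_+^{-\tau/4})|X|$ by (1), and so $|X|$ is bounded.
A nonzero curvature component contains $\Lb$ at most twice, so it is $O(\lambda_+w^{-2-\tau})=O(\lambda_+^{-\tau/2})$.
\end{proof}

\begin{proposition}\label{P:Busemann}
The function $B^+:\M\to(-\infty,\infty]$ is continuous.
For every $c$, the set $\partial\cP_c=\{B^+=c\}$ is a nonempty, connected, achronal topological hypersurface.
From each of its points issues a future complete null geodesic in $\partial\cP_c$, which enters $\cD'$ and from then on satisfies the hypotheses of Lemma \ref{L:ray}.
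\end{proposition}

We call these geodesics \emph{rays}.

\begin{proof}
A curve from $z$ which arrives at a time at most $c$ lies in $\cW$ once it has left the compact set $J^+(z)\cap J^-(K)$.
Lemma \ref{L:causal}(1) bounds its arrival time from below, so $B^+(z)>-\infty$.
If $B^+(z)<c$, some causal curve from $z$ enters the interior of $\Omega_c^-$, and then the same is true for all nearby points.
Thus $B^+$ is upper semicontinuous.

Let $z_j\in\cP_c$ converge to $z$, and take causal curves $\gamma_j$ from $z_j$ which arrive before $c+1/j$.
They have a future inextendible limit curve $\gamma$ starting at $z$, which eventually leaves the closed set $J^-(K)$.
By Lemma \ref{L:barrier} applied to $\gamma_j$, it then lies in $\cW$, hence eventually in $\cD'\cap\{t>0\}$, and hence in $\Omega_c^+$.
As $q$ is bounded along $\gamma$, \eqref{phi} shows that $\gamma$ ends up in $\Omega_{c'}^-$ for every $c'\in I$ with $c'>c$.
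So $\gamma\subset\cP_c$.
In particular $\cP_c$ is closed, and $B^+$ is continuous.

Since $J^-(\cP_c)=\cP_c$, the boundary $\partial\cP_c$ is an achronal topological hypersurface, and $B^+=c$ on it.
If $z\in\partial\cP_c$, the curve $\gamma$ cannot meet the interior of $\cP_c$.
It is therefore achronal, and so a null geodesic.
In $\cD'$ it satisfies $p\ge\phi_c^-$, for otherwise it would meet $\Omega_{c'}^-$ for some $c'<c$.

Now let $z$ be an interior point of $\cP_c$.
Move slightly into the chronological future of $z$, follow a causal curve in $\cP_c$ to $\cD'$, and then follow $Z$.
By \eqref{uq} we meet $\partial\cP_c$ at a point $z'\in I^+(z)\cap\cD'$.
Lemma \ref{L:ray}(2) gives $B^+(z)\le B^+(z'-\delta\partial_p)<c$ for small $\delta$.
Hence $\partial\cP_c=\{B^+=c\}$.

For large $R_1$, the connected set $\{t=0,\ x_n\ge|y|,\ r\ge R_1\}$ lies in $\Omega_c^-\cap\cD'$.
Each orbit of $Z$ starting there meets $\partial\cP_c$ exactly once, at a point which depends continuously on the orbit.
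These points form a connected subset of $\partial\cP_c$.
The flow of $Z$ preserves $x/r$ and $\bar v-\bar u$, and along a ray these tend to $\xi$ and $\infty$.
So every ray ends up in this subset, and $\partial\cP_c$ is connected.
\end{proof}

Let $\gamma$ be a ray from $z\in\partial\cP_c$.
Since $\gamma$ is achronal, the past light cone of $\gamma(\lambda)$ is smooth near $z$.
It lies in $\cP_c$, and we call it a \emph{supporting cone}.
In the same way $\partial\cF_b$ is ruled by past rays and is supported by future light cones.
Next we describe the traces of $\cP_c$ and $\cF_b$ on the initial slice.
Put $c_b=b+\ell_b$.

\begin{lemma}\label{L:gap}
For large $|y|$, the line $x_n\mapsto(0,y,x_n)$ in $\{t=0\}$ meets $\cP_c$ in a half-line $[f_c^+(y),\infty)$ and $\cF_b$ in a half-line $(-\infty,f_b^-(y)]$.
The \emph{gap} $d=f_c^+-f_b^-$ satisfies
\begin{equation}\label{gap}
d(y)=c_b-c+m_\xi\Gamma(y)+o(1),
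\end{equation}
and for $c=c_b$ the error is $O(|y|^{3-n-\epsilon})$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:barrier}, the points with $x_n\ge|y|$ lie in $\cP_c$ and those with $x_n\le-|y|$ do not.
At a point of $\partial\cP_c$ on the line we have $\phi_c^-\le p=-2s\le\phi_c^+$.
So $\varrho\approx w\approx q\approx|y|$ and $s=-c/2+O(|y|^{1-\tau})$.
A ray from this point starts with velocity $\partial_s+O(|y|^{-\tau/2})$, so $\partial_{x_n}$ points into the supporting cones.
Hence the closed set $\cP_c$ meets the line in a half-line, and
\[
f_c^+=-c+\frac12\int_{-c/2}^\infty h_{ss}(c,s,y)\,ds+O(|y|^{1-2\tau}).
\]
By time reversal,
\[
f_b^-=-b-\frac12\int_{-\infty}^{-b/2}h_{ss}(b,s,y)\,ds+O(|y|^{1-2\tau}).
\]
Since $\partial_ph_{ss}=O(\varrho^{-1-\tau/2})$, replacing $c$ by $b$ in the first integral changes it by $O(|c-b|\,|y|^{-\tau/2})$.
Now apply Proposition \ref{P:delay}, and recall that $c_b=b$ for $n\ge4$.
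\end{proof}

\section{The inequality}\label{S:inequality}

\begin{lemma}\label{L:support}
At points of $\U$, the supporting cones of $\partial\cP_c$ satisfy $\liminf\theta\ge0$, and those of $\partial\cF_b$ satisfy $\limsup\theta\le0$, as the vertex goes to infinity along the ray.
\end{lemma}

\begin{proof}
Let $\gamma$ be a future ray with $\gamma(0)\in\U$, and choose $\lambda_1$ with $\gamma([\lambda_1,\infty))\subset\U$.
The past cone of $\gamma(\lambda)$ obeys the Raychaudhuri equation
\begin{equation}\label{Raychaudhuri}
\dot\theta=-|\chi|^2-\Ric_\g(\dot\gamma,\dot\gamma).
\end{equation}
The NEC on $\U$ gives $\theta(\lambda_1)\ge-(n-1)/(\lambda-\lambda_1)$, and \eqref{A} gives $\theta(0)\ge\theta(\lambda_1)$.
The second claim follows by time reversal.
\end{proof}

The next proposition is a variant of Galloway's null splitting theorem.
In it, $\cP_c$ and $\cF_b$ may be formed with different directions $\xi$.

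\begin{proposition}\label{P:touch}
Suppose that $\cP_c$ and $\cF_b$ meet but have disjoint interiors.
Then $\partial\cP_c=\partial\cF_b$.
This set is a smooth, totally geodesic null hypersurface, and its generators are complete null lines.
\end{proposition}

\begin{proof}
Each of the two sets is the closure of its interior, so $N=\cP_c\cap\cF_b$ lies in both boundaries.
A future ray and a past ray from $z\in N$ stay in $N$.
As $N$ is achronal, they join without a corner to a complete null line, and this is the only null line in $N$ through $z$.

Theorem \ref{T:Galloway} applies at every point of $N\cap\U$ by Lemma \ref{L:support}.
The lower bound for $\chi$ follows by comparison with the cones whose vertex lies a small fixed distance along the ray.
So near such a point $N$ agrees with both boundaries, is smooth, and has $\theta=0$.

Given a line in $N$, take a small smooth spacelike section $S$ of $N\cap\U$ which meets it.
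The lines through $S$ have no focal points of $S$ and do not meet each other, again because $N$ is achronal.
They form a smooth null hypersurface, which is open in both boundaries by invariance of domain.
Thus $N$ is open and closed in the connected sets $\partial\cP_c$ and $\partial\cF_b$, and it equals both.
Finally, we integrate \eqref{Raychaudhuri} along a generator from the far past to the far future.
Since $\theta=0$ at both ends, \eqref{A} gives $\chi=0$.
\end{proof}

If the two sets do not meet, their gap is almost superharmonic near infinity.
It will be important that the constants in the next lemma do not depend on $c$.

\begin{lemma}\label{L:comparison}
For every $b$ there are $\rho_0$ and $C_0$ with the following property.
Let $c\ge c_b$ and $\cP_c\cap\cF_b=\varnothing$.
Then $f_c^+(y)=\min\{x_n:(0,y,x_n)\in\cP_c\}$ is defined for $|y|\ge\rho_0$, and $d=f_c^+-f_b^-$ is positive and lower semicontinuous there.
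If $W$ is smooth with $|\nabla W|\le|y|^{-1/4}$, and $d-W$ has a negative local minimum at a point $y_0$ with $\rho=|y_0|>\rho_0$, then
\begin{equation}\label{super}
\Delta W\le C_0\rho^{-1/4}\left(|\nabla^2W|+\rho^{-1}|\nabla W|+\rho^{-2}|W|\right)\qquad\text{at }y_0.
\end{equation}
Here the derivatives are those of Euclidean $\R^{n-1}$.
\end{lemma}

\begin{proof}
Choose $\rho_0$ so that Lemma \ref{L:gap} applies to $\cF_b$ and $\cP_{c_b}$.
The first claims follow since $\cP_c$ and $\cF_b$ are closed and disjoint, and $\cP_c\supset\cP_{c_b}$.

The null expansion $H+\tr k$ of a graph $x_n=\varphi(y)$ in $\{t=0\}$, with respect to the upward normal and with the trace taken over the graph, has the form
\[
\theta[\varphi]=-\mathsf a^{ij}(y,\varphi,\nabla\varphi)\varphi_{ij}+\mathsf b(y,\varphi,\nabla\varphi).
\]
For $|y|=\rho$ and $|\nabla\varphi|\lesssim\rho^{-1/4}$, \eqref{decay} gives
\begin{gather*}
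\mathsf a^{ij}=\delta^{ij}+O(\rho^{-1/4}),\qquad\partial_{\nabla\varphi}\mathsf a=O(1),\\
\partial_\varphi\mathsf a,\ \partial_{\nabla\varphi}\mathsf b=O(\rho^{-1-\tau}),\qquad\partial_\varphi\mathsf b=O(\rho^{-2-\tau}).
\end{gather*}
A supporting cone of $\partial\cF_b$ over $y_0$ cuts the slice in the graph of a function $\varphi^-\le f_b^-$, with equality at $y_0$.
Let $\delta>0$.
If the vertex is far enough, Lemma \ref{L:support} and the time-reversed Lemma \ref{L:ray} give
\[
\theta[\varphi^-]\le\delta,\qquad|\nabla\varphi^-|\lesssim\rho^{-1/4},\qquad|\nabla^2\varphi^-|\lesssim\rho^{-5/4}\qquad\text{at }y_0,
\]
with constants that depend only on $b$.
The function $\varphi=\varphi^-+W-W(y_0)+d(y_0)$ touches $f_c^+$ from below at $y_0$.
Its graph therefore touches the supporting cones of $\partial\cP_c$ from below, and Lemma \ref{L:support} yields $\theta[\varphi](y_0)\ge0$.
Subtracting, we find at $y_0$
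\[
-\delta\le\theta[\varphi]-\theta[\varphi^-]\le-\Delta W+C_0\rho^{-1/4}\left(|\nabla^2W|+\rho^{-1}|\nabla W|+\rho^{-2}d\right).
\]
Since $0<d(y_0)<W(y_0)$, this proves \eqref{super}.
\end{proof}

\begin{proposition}\label{P:inequality}
We have $m_\xi\ge0$ for all $\xi$, that is, $E\ge|P|$.
If $m_\xi=0$, then for every $b$ the sets $\cF_b$ and $\cP_{c_b}$ satisfy the hypotheses of Proposition \ref{P:touch}.
\end{proposition}

\begin{proof}
\emph{Step 1: if $\liminf_{|y|\to\infty}(f_c^+-f_b^-)>0$, then $\cP_c\cap\cF_b=\varnothing$.}
Suppose that $z\in\cP_c\cap\cF_b$.
The past and future rays from $z$ form an inextendible causal curve in $\cF_b$ on which $B^+\le B^+(z)$.
By Lemma \ref{L:barrier} and its time reverse,
\begin{equation}\label{overlap}
\cP_c\cap\cF_b\subset\cW\cup\bigl(J^+(K)\cap J^-(K)\bigr).
\end{equation}
So the curve either meets the compact set $J^+(K)\cap J^-(K)$, or it lies in $\cW$ and crosses $\{t=0\}$.
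The set $\cP_c\cap\cF_b\cap\cW\cap\{t=0\}$ is bounded: Lemma \ref{L:barrier} gives $|x_n|\le|y|$ at its far points, and these are excluded by the assumption on the gap.
Thus all our curves meet a fixed compact set, and $B^+$ attains its minimum $c_*\le c$ on $\cF_b$.
Proposition \ref{P:touch} gives $\partial\cP_{c_*}=\partial\cF_b$.
This is impossible, since $f_{c_*}^+\ge f_c^+>f_b^-$ for large $|y|$.

\smallskip

\emph{Step 2: the case $n=3$, $m_\xi<0$ does not occur.}
In this case $d\to\infty$ by \eqref{gap}, so $\cP_c\cap\cF_b=\varnothing$ for every $c$.
Fix $b$, and for $0\le\beta<4|m_\xi|$ consider
\[
W=\beta\log(|y|/\rho_1)+|y|^{-1/8}-\rho_1^{-1/8}\qquad\text{on }\{|y|\ge\rho_1\}.
\]
We have $\Delta W=\frac1{64}|y|^{-17/8}$, while the right side of \eqref{super} is $O(\rho^{-9/4}\log\rho)$.
So we can fix $\rho_1$, independently of $\beta$ and $c$, such that \eqref{super} fails everywhere.
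For $c\ge c_b$, the function $d-W$ is positive at $|y|=\rho_1$ and tends to infinity.
Lemma \ref{L:comparison} gives $d\ge W$.
Letting first $\beta\to4|m_\xi|$ and then $|y|\to\infty$, we obtain
\[
c_b-c\ge-4|m_\xi|\log\rho_1-1,
\]
which is false for large $c$.

\smallskip

\emph{Step 3: the Liouville argument.}
Suppose that $m_\xi\le0$.
By Step 2, $m_\xi\Gamma\le0$ and $m_\xi\Gamma\to0$ in all dimensions.
Step 1 applies to every $c<c_b$, so $\cF_b$ does not meet the interior of $\cP_{c_b}$.
Assume that it does not meet $\cP_{c_b}$ at all, and let
\[
W=\delta|y|^{3-n-\epsilon/2},\qquad\text{so that}\qquad\Delta W=\tfrac\epsilon2\left(n-3+\tfrac\epsilon2\right)|y|^{-2}W.
\]
Choose $\rho_1$ so that \eqref{super} fails for $\rho\ge\rho_1$, and then $\delta>0$ so small that $d\ge W$ at $|y|=\rho_1$.
Since $d-W\to0$ at infinity, Lemma \ref{L:comparison} gives $d\ge W$.
This contradicts the bound $d\le C|y|^{3-n-\epsilon}$ from Lemma \ref{L:gap}.
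Hence Proposition \ref{P:touch} applies to $\cF_b$ and $\cP_{c_b}$.
Then $d=0$, and Lemma \ref{L:gap} shows that $m_\xi=0$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

Until the end of Proposition \ref{P:Minkowski} we assume $E=|P|$, and fix $\xi$ with $m_\xi=0$.
By Propositions \ref{P:inequality} and \ref{P:touch} and time reversal, the open set
\[
\M_0=\{B^+<\infty\}=\{B^->-\infty\}
\]
is the disjoint union of the closed, connected, totally geodesic null hypersurfaces $N_c=\partial\cP_c$, which we call \emph{leaves}.
A limit of generators is a null geodesic on which $B^+$ is constant, and hence a generator.
So the generators define a continuous null line field on $\M_0$.
It is parallel along each leaf.
We call a null frame \emph{adapted} if $L$ spans this line.

We do not know yet that the leaves vary smoothly.
The next lemma replaces this; its first part is the familiar Lipschitz property of geodesic foliations of codimension one, compare \cite{Zeghib}.
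Let $\beta(\delta)$ be a smooth curve in $\M_0$ with $\beta(0)=z$, and take a parallel null frame along $\beta$ which is adapted at $z$.
The line at $\beta(\delta)$ is spanned by $L+V+\frac12|V|^2\Lb$ for a unique $V=V^i(\delta)e_i$, and $V(0)=0$.

\begin{lemma}\label{L:Lipschitz}
We have $V=O(\delta)$.
If the leaf $N$ through $z$ is geodesically complete and $\Rm(X,L)Y=0$ for all $X,Y\in TN$, then $V=o(\delta)$.
\end{lemma}

\begin{proof}
Let $\delta_j\to0$ be nonzero, and put $\varepsilon_j=|\delta_j|+|V(\delta_j)|$.
After passing to a subsequence, $(\delta_j,V(\delta_j))/\varepsilon_j\to(\delta_0,V_0)\ne0$, and the points $\beta(\delta_j)$ lie weakly on one side of $N$.
The vector $e_i+V^i\Lb$ at $\beta(\delta_j)$ is tangent to the leaf through that point, so its geodesic never crosses $N$.
The difference quotients of these geodesics converge to a Jacobi field $Y$ along the geodesic $\alpha\subset N$ with $\dot\alpha(0)=e_i$, where $Y(0)=\delta_0\beta'(0)$ and $\dot Y(0)=V_0^i\Lb$.
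Extend $L$ parallel along $\alpha$.
Then $\psi=-\g(Y,L)$ does not change sign, and $\dot\psi(0)=V_0^i$.
If $\delta_0=0$, then $\psi(0)=0$, and so $V_0=0$, a contradiction.
This proves the first claim.
Under the additional assumptions, $\ddot\psi=-\g(\Rm(\dot\alpha,L)\dot\alpha,Y)=0$ on all of $\R$.
Hence $\psi$ is constant and $V_0=0$.
\end{proof}

The \emph{weight} of a component of $\Rm$ or $\nabla_X\Rm$ in an adapted frame is the number of $L$'s minus the number of $\Lb$'s among its four arguments.
Put $\kappa=\Rm(L,\Lb,\Lb,L)$.

\begin{lemma}\label{L:Bianchi}
Let $\mathcal V\subset\M_0$ be an open set on which the NEC holds, and which contains the future ray from each of its points.
Then on $\mathcal V$ all components of $\Rm$ of nonnegative weight vanish, except possibly $\pm\kappa$.
Moreover, $\kappa\ge0$ and the scalar curvature equals $-2\kappa$.
If $\kappa=0$ on $\mathcal V$, then $\mathcal V$ is flat.
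\end{lemma}

\begin{proof}
For $X,Y$ tangent to a leaf, $\Rm(X,Y)L$ is a multiple of $L$.
So $\Ric_\g(L,L)=0$, and the only components of positive weight which remain are $\Rm(L,\Lb,L,e_i)=\pm\Ric_\g(L,e_i)$.
These vanish too, because $L$ minimizes $\Ric_\g$ among null vectors.

Suppose now that all components of weight at least $j$ vanish on $\mathcal V$.
Parallel transport along a leaf preserves adapted frames, so the same is true for $\nabla_{e_i}\Rm$.
Next let $\beta'(0)=\Lb$.
The frame $L+V+\frac12|V|^2\Lb$, $\Lb$, $e_i+V^i\Lb$ is adapted along $\beta$.
Expanding in $V=O(\delta)$, we see that in the parallel frame the components of weight at least $j+1$ are $O(\delta^2)$.
Hence the components of $\nabla_{\Lb}\Rm$ of weight at least $j+1$ vanish.
Let $(X_1,X_2,X_3,X_4)$ be frame vectors of total weight $j-1$ with $X_1,X_2\ne L$.
The Bianchi identity gives
\[
(\nabla_L\Rm)(X_1,X_2,X_3,X_4)=-(\nabla_{X_1}\Rm)(X_2,L,X_3,X_4)-(\nabla_{X_2}\Rm)(L,X_1,X_3,X_4)=0.
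\]
In a parallel frame this component of $\Rm$ is constant along the future ray, so it vanishes by Lemma \ref{L:ray}(4).

By the pair symmetry, every component of weight at most zero other than $\pm\kappa$ is of this type.
The case $j=1$ proves the first claim, and if $\kappa=0$ the cases $j=0,-1$ prove flatness.
The first claim gives $\Ric_\g(e_i,e_j)=0$ and $\Ric_\g(L,\Lb)=\kappa$, and hence the value of the scalar curvature.
The NEC for $L+\delta e_1+\frac12\delta^2\Lb$ reads $\delta^2\kappa+O(\delta^3)\ge0$.
\end{proof}

\begin{lemma}\label{L:flat}
Suppose that the NEC holds on $\M_0$.
Then every leaf is affinely isomorphic to $\R^n$, the null line field is parallel, and $\M_0$ is flat.
\end{lemma}

\begin{proof}
Let $N=N_c$.
Lemma \ref{L:Bianchi} with $\mathcal V=\M_0$ gives $\Rm(X,L)Y=0$ for $X,Y\in TN$.
The Bianchi identity within $N$ shows that the curvature of $N$ is parallel along the generators, so it vanishes by Lemma \ref{L:ray}(4).
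Let $Q$ be the intersection of $N$ with a smooth spacelike Cauchy surface.
Then $N\cong Q\times\R$, the Riemannian manifold $Q$ is connected and flat, and projection along the generators maps spacelike sections of $N$ isometrically to $Q$.

For large $\rho_1$, the graph $S$ of $f_c^+$ over $\{|y|\ge\rho_1\}$ is such a section.
Its slope tends to zero, so its metric is asymptotic to $|dy|^2$.
The generators through $S$ stay in $\cW$, and so meet $S$ only once.
By \eqref{overlap}, all other generators meet a fixed compact set.
Thus $Q$ is the union of a compact set and a copy of $S$.
It is complete, with the same asymptotic volume ratio as Euclidean space, so $Q=\R^{n-1}$ by the Bishop--Gromov theorem.
Therefore $N$ carries a parallel adapted frame.
Its tangential part is the frame of affine coordinates $(\lambda,y')$, which range over $\R\times\R^{n-1}$ because the generators are complete.
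By Lemma \ref{L:Lipschitz}, the line field is parallel along every curve in $\M_0$.

It remains to show that $\kappa=0$.
Since the line field is parallel, we now have $(\nabla_{\Lb}\Rm)(e_i,L,\Lb,L)=0$.
In the parallel frame on $N$, the Bianchi identity becomes
\[
e_i(\kappa)=-L\bigl(\Rm(\Lb,e_i,\Lb,L)\bigr).
\]
We integrate this in $\lambda$ and along a segment in $y'$.
By Lemma \ref{L:ray}(4) and its time reverse, the integral $\int_\R\kappa\,d\lambda$ has the same value on all generators of $N$.

To compute it, note that the Christoffel symbols are $O(r^{-1-\tau})$ on $S$.
So the Euclidean length of the parallel field $L$ is bounded above and below on $S$.
On the generator through the point of $S$ over $y$, Lemmas \ref{L:frame} and \ref{L:ray}(1) bound the scalar curvature and give
\[
\int_\R\kappa\,d\lambda\lesssim\int_\R(|y|+|\lambda|)^{-1-\tau/2}\,d\lambda\longrightarrow0\qquad\text{as }|y|\to\infty.
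\]
Since $\kappa\ge0$, it vanishes, and Lemma \ref{L:Bianchi} finishes the proof.
\end{proof}

\begin{proposition}\label{P:Minkowski}
If the NEC holds on $\M_0$, then $(\M,\g)$ is Minkowski space.
\end{proposition}

\begin{proof}
Take an adapted frame at a point of $\M_0$.
Let $\beta:(\hat u_-,\hat u_+)\to\M_0$ be the maximal geodesic in $\M_0$ with initial velocity $\Lb$.
It is transverse to the leaves, so $B^+$ increases strictly along it.
Transport $L^\perp$ parallel along $\beta$ and exponentiate.
By Lemma \ref{L:flat}, we obtain an isometry from a slab $\{\hat u_-<\hat u<\hat u_+\}$ in Minkowski space, where $\hat u$ is a linear null coordinate, onto a set $\{c_-<B^+<c_+\}$.
It takes the level sets of $\hat u$ to the leaves.

Let $c,c'\in(c_-,c_+)$.
Along a radial curve in the graph of $f_c^+$, the parallel form $d\hat u$ converges to a nonzero multiple $\alpha_c\,dp$ of $dp$.
The vertical distance $f_c^+-f_{c'}^+$ tends to $c'-c$ by \eqref{gap}, and the Christoffel symbols tend to zero.
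Hence
\[
\hat u(N_{c'})-\hat u(N_c)=\alpha_c(c'-c),
\]
and $B^+$ is an affine function of $\hat u$.
If $\hat u_+$ were finite, then so would be $c_+$.
The slab built from a point of $N_{c_+}$ would then contain an extension of $\beta$, which is impossible.
So $\hat u_+=\infty$, and likewise $\hat u_-=-\infty$.
Thus an open subset of the connected manifold $\M$ is isometric to $\R^{n,1}$.
Being geodesically complete, it is all of $\M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The inequality is Proposition \ref{P:inequality}.
If (a) holds, the generators of the leaves are null lines as in (b), and Proposition \ref{P:Minkowski} gives (c).

If (c) holds, the Gauss equation gives $\Ric_g=O(|k|^2)=O(r^{-2-2\tau})$ on $\{t=0\}$.
By the formula
\begin{equation}\label{MT}
E=-\frac1{(n-1)(n-2)\omega_{n-1}}\lim_{r\to\infty}\int_{S_r}\bigl(\Ric_g-\tfrac12R_gg\bigr)(r\partial_r,\nu)\,dA,
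\end{equation}
see \cite{MT}, we have $E=0$.
Since $E\ge|P|$, (a) follows.

Finally, let a null line $\gamma$ depart from $(b,\xi^-)$ and arrive at $(c,\xi^+)$.
Form $\cF_b$ with $\xi^-$ and $\cP_c$ with $\xi^+$.
Both contain $\gamma$.
From an interior point of $\cP_c$, a causal curve arrives at $(c',\xi^+)$ for some $c'<c$.
Join its point with coordinate $s$ to the point of $\gamma$ with coordinate $2s$ by a straight segment.
The tangent vector has squared $\eta$-length $-2(c-c')s+o(s)$ and components $O(\sqrt s)$ in the boosted frame.
So the segment is timelike for large $s$, and the interior of $\cP_c$ lies in $I^-(\gamma)$.
Likewise the interior of $\cF_b$ lies in $I^+(\gamma)$.
As $\gamma$ is achronal, the two interiors are disjoint.
This forces $\xi^+=\xi^-$, since otherwise both would contain the far points of $\{t=0\}$ in the direction $\xi^+-\xi^-$, by Lemma \ref{L:barrier}.
Proposition \ref{P:touch} now gives $d=0$, and Lemma \ref{L:gap} shows that $c=c_b$ and $m_{\xi^+}=0$.
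Hence $E=|P|$.
\end{proof}

\appendix

\section{The time delay}\label{A:delay}

\begin{proof}[Proof of Proposition \ref{P:delay}]
Fix $\Lambda>|b|$.
Multiplying $h$ by a cutoff function of $r$, we may regard it as a smooth tensor on $\{|t|\le r+\Lambda\}\subset\R^{n,1}$.
Let $G'$ be the linearization of the Einstein tensor at $\eta$, applied to $h$.
It is divergence free, and \eqref{decay} gives
\[
\|G'\|\lesssim\sigma^{-n-\epsilon}+\sigma^{-2-2\tau}\lesssim\sigma^{-n-\epsilon}.
\]
Apply the divergence theorem to $G'(\partial_s,\cdot)$ on the two wedges between $\{t=0\}$ and $\{p=b\}$ inside $\{r\le\rho\}$.
This yields
\begin{equation}\label{Stokes}
\left|\int_{t=0,\,r\le\rho}G'(\partial_s,\partial_t)\,dx-\int_{p=b,\,r\le\rho}G'(\partial_s,\partial_s)\,ds\,dy\right|\le\int|G'(\partial_s,\partial_r)|\,dt\,dA,
\end{equation}
where the last integral is over the part of $\{r=\rho\}$ between the two hyperplanes.
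Consider its half with $t\ge0$, on which $p\le b$.
As in Lemma \ref{L:frame}, \eqref{angle} gives $\|\partial_s\|\,\|\partial_r\|\lesssim1$ and $\sigma^2\gtrsim|y|^2+\rho|u|$.
So this half contributes at most a constant times
\[
\int_{S_\rho}\int_\R(|y|^2+\rho|u|)^{-\frac{n+\epsilon}2}\,du\,dA\lesssim\rho^{-1}\int_{S_\rho}|y|^{2-n-\epsilon}\,dA\lesssim\rho^{-\epsilon}.
\]
The other half is symmetric, and thus the right side of \eqref{Stokes} tends to zero.

With spatial indices $i,j$, we have
\[
G'(\partial_t,\partial_t)=\tfrac12(h_{ij,ij}-h_{ii,jj}),\qquad G'(\partial_t,\partial_j)=k'_{ij,i}-k'_{ii,j},
\]
where the linearized second fundamental form satisfies $k'=k+O(r^{-1-2\tau})$.
By \eqref{EP}, the first integral in \eqref{Stokes} tends to $(n-1)\omega_{n-1}m_\xi$.
With $i$ now running over the $y$-directions, we also have
\[
G'(\partial_s,\partial_s)=-\tfrac12\Delta_yh_{ss}+\partial_s\bigl(h_{is,i}-\tfrac12h_{ii,s}\bigr).
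\]
Let $T(y)=\frac12\int_\R h_{ss}(b,s,y)\,ds$.
By Lemma \ref{L:frame} and \eqref{integral}, $T=O(|y|^{1-\tau})$ and
\[
-\Delta T=\int_\R G'(\partial_s,\partial_s)\,ds=O(|y|^{1-n-\epsilon}),\qquad\int_{\R^{n-1}}(-\Delta T)\,dy=(n-1)\omega_{n-1}m_\xi,
\]
where all integrals converge absolutely.
Since $\epsilon<1$, the Newtonian potential of $-\Delta T$ on $\R^{n-1}$ equals $m_\xi\Gamma+O(|y|^{3-n-\epsilon})$.
It differs from $T$ by an entire harmonic function of sublinear growth, which is a constant $\ell_b$ by Liouville's theorem.
If $n\ge4$, then $\tau>1$, so $T\to0$ and $\ell_b=0$.
\end{proof}

\section{The averaged energy condition}\label{B:averaged}

\begin{proof}[Proof of Theorem \ref{T:averaged}]
Proposition \ref{P:inequality} used only \eqref{A}, so $E\ge|P|$.

Suppose that $E=0$.
Then $m_\xi=0$ for every $\xi$, and we have a family of totally geodesic leaves in every direction.
We indicate the direction by a subscript.
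Fix $\xi_0$ and a point $z$ with $B_{\xi_0}^+(z)<\infty$.

If $B_\xi^+(z)<c$, the ray from $z$ contains a point strictly below the barrier $\phi_c^-$, and this point stays below the barrier when $\xi$ is varied slightly.
So $B_\xi^+(z)$ is upper semicontinuous in $\xi$.
It is also bounded below, by the first step in the proof of Proposition \ref{P:Busemann}.
For $\xi$ near $\xi_0$, let $L_\xi$ be the direction of the generator through $z$.
The map $\xi\mapsto L_\xi$ is injective, since the generator arrives in the direction $\xi$.

It is also continuous.
Indeed, let $\xi_j\to\xi$.
Along a subsequence, $B_{\xi_j}^+(z)\to c\le B_\xi^+(z)$ and the future rays converge to a future inextendible null geodesic.
By Lemma \ref{L:barrier} this geodesic eventually lies in $\cD'$ between the barriers for $(c,\xi)$, and so it arrives at $(c,\xi)$ by Lemma \ref{L:ray}(1).
Thus $B_\xi^+$ is constant along it, and its direction is $L_\xi$.

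By invariance of domain, the $L_\xi$ fill an open set of null directions at $z$.
For each of them $\Rm(X,L_\xi,L_\xi,X)=0$ whenever $X\perp L_\xi$.
By analyticity this holds for all null directions, and so the sectional curvature at $z$ is constant \cite[Chapter 8]{ONeill}.
By Schur's lemma the constant does not change along a ray, and it is zero by \eqref{decay}.
Hence $\M_0=\{B_{\xi_0}^+<\infty\}$ is flat, and Proposition \ref{P:Minkowski} applies.

Now suppose that $m_\xi=0$ for one $\xi$, and that the scalar curvature vanishes on $\U$.
Fix $b$ and let $c=c_b$.
By Lemma \ref{L:barrier}, the open set $\{B^+<c+1\}\setminus J^-(K)$ lies in $\U$.
It contains the future ray from each of its points, so it is flat by Lemma \ref{L:Bianchi}.
By time reversal, $\{B^->b-1\}\setminus J^+(K)$ is flat as well.
The sets $\cP_c$ and $\cF_b$ are the two sides of their common boundary, so their union is $\M$.
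By Lemma \ref{L:causal}(3), $\Rm$ therefore vanishes at all far points of $\{t=0\}$.
The Gauss equation and \eqref{MT} give $E=0$, which is the case treated above.
\end{proof}

\end{document}
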